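\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
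\DeclareMathOperator{\Tr}{Tr}

\title{Fusion categories without a pivotal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a complex fusion category of rank $28$ and global dimension $64$ which has no pivotal structure, and which is not even Morita equivalent to a category that has one. This disproves a conjecture of Etingof, Nikshych and Ostrik. The example comes from a modular category whose braiding has a mirror symmetry that is shared by none of its twists. Conformal embeddings give an infinite family of further examples. Their Drinfeld centres are modular and contain Lagrangian algebras which have half-integer spin for every choice of twist.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $q:G\to\CC^\times$ be a non-degenerate quadratic form on a finite abelian group, and let
$$p=\sum_{g\in G}q(g)$$
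be its Gauss sum. If $q$ is isomorphic to $q^{-1}$, then $p$ is real. If $q$ has a Lagrangian subgroup $H$, then $p=|H|$ is positive. In this paper we show that both observations fail for general braided fusion categories, and we use this failure to construct fusion categories which are not pivotal.

\medskip

Quadratic forms classify braided fusion categories whose simple objects are invertible, and $q(g)$ is the braiding of $g$ with itself \cite{js}. For non-invertible objects the role of $q$ is taken by a twist, which is extra structure. In conformal field theory, the braiding describes the monodromy of conformal blocks and the twist records the conformal weights modulo integers \cite{ms}.

Davydov and Runkel \cite{dr} asked how much structure one gets from the monodromy alone. They axiomatised the monodromy matrices as b-categories and proved that unital b-categories are braided monoidal categories. It has since been shown that, under finiteness assumptions, the braiding also turns weak duals into duals \cite{ep,mc}. What remains is the twist. Twists correspond to pivotal structures, that is, to monoidal isomorphisms $X\to X^{**}$, and in this form the question makes sense without a braiding.

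Etingof, Nikshych and Ostrik conjectured that every fusion category has a pivotal structure \cite[Conj.\,2.8]{eno}. They proved this for pseudo-unitary categories, and they proved that the quadruple dual is always monoidally trivial. See \cite{ba,sh} for reformulations and \cite{lr} for a recent appearance of the conjecture. Our main result (Theorem \ref{main}) is that the conjecture is false, even up to Morita equivalence:

\begin{quote}\em
There is a fusion category $\C$ over $\CC$, of rank $28$, such that no fusion category Morita equivalent to $\C$ admits a pivotal structure.
\end{quote}

The two observations about quadratic forms enter as follows.

\medskip\noindent
{\bf\em Mirror symmetry:}
We construct a modular category $\N$ of rank $14$ which is braided equivalent to its reverse, although each of its two twists has a purely imaginary Gauss sum (Proposition \ref{mirror}). The equivalence is a tensor autoequivalence of $\N$ which exchanges its two pivotal structures. The category $\C$ is a $\ZZ/2$-graded extension of $\N$ built from this symmetry.

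\medskip\noindent
{\bf\em Locality without integer spin:}
The centre of a pivotal fusion category has a twist with positive Gauss sum (Proposition \ref{positive}). We find infinitely many products of two quantum group categories which are centres, but whose Gauss sums are all negative (Theorem \ref{family}). Their Lagrangian algebras satisfy the locality axiom of \cite{dr}, yet no twist assigns integer spin to all their summands (Corollary \ref{spin}).

\medskip

Both constructions rest on one sign. The Ising category has an object of dimension $\sqrt2$, and in a Galois conjugate this object has dimension $-\sqrt2$. If the two categories are glued along their fermions, the product of these objects splits into two invertible objects of dimension $-1$. Inside the Ising categories one can undo this sign by changing the pivotal structure. We place them in larger categories where this is impossible.

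The ingredients are known. Gluing along fermions goes back to Kitaev \cite{ki} and was developed in \cite{lkw,bgh}. The mirror symmetry of the even part of $su(2)_6$, which underlies Lemma \ref{su26}, appears in \cite{fcv}; related forms of it are a Witt relation in \cite{dmno} and an exceptional Brauer--Picard group in \cite{em}. Products of a category with one of its Galois conjugates were used in \cite[Rem.\,8.26]{eno} to avoid pseudo-unitarity, and signs of conjugates of square roots serve as Witt invariants in \cite{nrwz}. To our knowledge, no counterexample to the conjecture has been given before. We do not decide whether every \emph{braided} fusion category is pivotal.

\bigskip

Section \ref{sec:gauss} establishes the Gauss sum obstruction. Section \ref{sec:spin} recalls the gluing operation and computes two instances of it. The categories $\N$ and $\C$ are constructed in Section \ref{sec:main}. Section \ref{sec:family} contains the infinite family and does not depend on Sections \ref{sec:spin} and \ref{sec:main}. Open questions are collected in Section \ref{sec:concl}.

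\subsection*{Conventions}

We work over $\CC$ and follow the terminology of \cite{egno}. We write $\Z(\A)$ for the Drinfeld centre of $\A$, $\Inv(\A)$ for the group of isomorphism classes of invertible objects, and $\B^\rev$ for a braided category $\B$ with the inverse braiding. Morita equivalent fusion categories have braided equivalent centres. Sums over objects run over isomorphism classes of simple objects.

For a field automorphism $\tau$ of $\CC$, the conjugate $\A^\tau$ is obtained by applying $\tau$ to all structure constants of $\A$. This applies $\tau$ to dimensions and twists, and it leaves Frobenius--Perron dimensions unchanged.

\section{Twists and Gauss sums}\label{sec:gauss}

\subsection{Definitions}

A {\em pivotal structure} on a fusion category $\A$ is a monoidal isomorphism from the identity functor to the double dual functor. It defines dimensions $d(X)$, which are additive and multiplicative. It is {\em spherical} if $d(X)=d(X^*)$ for all $X$. Two pivotal structures differ by a monoidal automorphism of the identity functor, whose value on a simple object is the ratio of the two dimensions.

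For simple $X$, the number $|X|^2=d(X)d(X^*)$ can be defined without a pivotal structure, and it is positive \cite[Thm.\,2.3]{eno}. Hence the {\em global dimension} $\dim\A=\sum_X|X|^2$ and all its Galois conjugates are positive.

A {\em twist} on a braided fusion category $\B$ is an automorphism $\theta$ of the identity functor such that
\begin{equation}\label{bal}
\theta_{X\ot Y}=c_{Y,X}\,c_{X,Y}\,(\theta_X\ot\theta_Y)\ .
\end{equation}
The Drinfeld isomorphism gives a bijection between twists and pivotal structures \cite[\S\,8.10]{egno}. A braided tensor functor preserves twists if and only if it preserves the corresponding pivotal structures. Twists which correspond to spherical structures are called {\em ribbon}. For a ribbon twist and simple $X$ one has
\begin{equation}\label{trace}
\Tr(c_{X,X})=\theta_X\,d(X)\ ,
\end{equation}
and the same spherical structure gives the twist $\theta^{-1}$ on $\B^\rev$. A {\em modular category} is a non-degenerate braided fusion category with a ribbon twist.

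The {\em Gauss sum} of an arbitrary twist is
$$p(\B,\theta)=\sum_X\theta_X\,|X|^2\ .$$
For $u$ invertible and $X$ simple, we write $b(u,X)$ for the scalar $c_{X,u}c_{u,X}$.

\begin{lem}\label{twists}
Let $(\B,\theta)$ be a modular category. The twists on $\B$ are $\theta^u_X=b(u,X)\,\theta_X$ for $u\in\Inv(\B)$, and
$$p(\B,\theta^u)=\theta_u^{-1}\,p(\B,\theta)\ .$$
\end{lem}
\begin{proof}
The monoidal automorphisms of the identity functor of a modular category are exactly the $b(u,-)$ \cite[Thm.\,6.3]{gn}. By \eqref{bal} we have $\theta^u_X=\theta_u^{-1}\theta_{u\ot X}$. Tensoring with $u$ permutes the simple objects and preserves $|X|^2$.
\end{proof}

\subsection{Graded extensions}\label{graded}

Let $\A=\bigoplus_{g\in G}\A_g$ be a fusion category, faithfully graded by a finite abelian group. We recall the description of its centre from \cite[\S\,3]{gnn}.

Each character $\gamma$ of $G$ defines a half-braiding on the unit object, and hence an invertible object $\varepsilon_\gamma\in\Z(\A)$. These objects span a subcategory $\E\simeq\mathrm{Rep}(G)$. Its centraliser $\E'$ consists of the objects whose underlying object lies in $\A_0$. The group $G$ acts on $\Z(\A_0)$ by braided autoequivalences, and restriction of half-braidings
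$$F:\E'\to\Z(\A_0)$$
identifies $\E'$ with the category of $G$-equivariant objects. Equivalently, $\Z(\A_0)$ is the category of modules in $\E'$ over the algebra $R=\bigoplus_\gamma\varepsilon_\gamma$, and $F$ is the free module functor. Its adjoint $\Ind$ satisfies $F\Ind(Z)\simeq\bigoplus_{g}g(Z)$.

\begin{lem}\label{descent}
Let $\theta$ be a twist on $\Z(\A)$ which is trivial on $\E$. There is a unique twist $\bar\theta$ on $\Z(\A_0)$ such that $F$ preserves twists. It is $G$-invariant, and
$$p(\Z(\A),\theta)=|G|\;p(\Z(\A_0),\bar\theta)\ .$$
\end{lem}
\begin{proof}
For $W\in\E'$, equation \eqref{bal} gives $\theta_{R\ot W}=\id_R\ot\theta_W$. So $\theta$ acts by module maps on every $R$-module in $\E'$, and this defines $\bar\theta$. Each simple $Z\in\Z(\A_0)$ occurs in $F(W)$ for some simple $W$, and then every $g(Z)$ occurs there too. Hence $\bar\theta_Z=\theta_W=\bar\theta_{g(Z)}$, which proves uniqueness and invariance. It follows that the corresponding dimensions satisfy $d(W)=\bar d(FW)$ and $\bar d(gZ)=\bar d(Z)$.

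If a simple object $W$ is not in $\E'$, then $\gamma\mapsto b(\varepsilon_\gamma,W)$ is a non-trivial character. Since $\theta_{\varepsilon_\gamma\ot W}=b(\varepsilon_\gamma,W)\theta_W$, the orbit of $W$ under the $\varepsilon_\gamma$ contributes zero to the Gauss sum. Writing $[FW:Z]$ for the multiplicity of $Z$ in $FW$, we obtain
\begin{align*}
p(\Z(\A),\theta)&=\sum_{W\in\E'}\sum_Z\theta_W\,[FW:Z]\,\bar d(Z)\,d(W^*)\\
&=\sum_Z\bar\theta_Z\,\bar d(Z)\,d\big(\Ind(Z)^*\big)
=|G|\sum_Z\bar\theta_Z\,\bar d(Z)\,\bar d(Z^*)\ .\qedhere
\end{align*}
\end{proof}

\subsection{The obstruction}

A pivotal structure on $\A$ induces one on $\Z(\A)$, and hence a twist. For spherical structures the next statement is due to M\"uger \cite[Thm.\,1.2]{mu}.

\begin{prop}\label{positive}
Let $\A$ be a pivotal fusion category and let $\theta$ be the induced twist on $\Z(\A)$. Then $p(\Z(\A),\theta)=\dim\A$.
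\end{prop}
\begin{proof}
If $j$ is the pivotal structure, then $X\mapsto((j_{X^*})^*)^{-1}$ is a second one, with dimensions $d(X^*)$. Therefore $\chi(X)=d(X)/d(X^*)$, for simple $X$, defines a monoidal automorphism of the identity functor. Its values form a finite subgroup $G\subset\CC^\times$. This group grades $\A$ faithfully, and the trivial component $\A_0$ is spherical.

The functor $F$ of Section \ref{graded} preserves the induced pivotal structures. So $\theta$ is trivial on $\E$, and $\bar\theta$ is the twist induced by the spherical structure of $\A_0$. By Lemma \ref{descent} and M\"uger's theorem, $p(\Z(\A),\theta)=|G|\dim\A_0$. This equals $\dim\A$, because the components of a faithful grading have the same global dimension \cite[Cor.\,4.28]{dgno}.
\end{proof}

\begin{cor}\label{criterion}
Let $\C$ be a fusion category such that no twist on $\Z(\C)$ has a positive Gauss sum. Then no fusion category Morita equivalent to $\C$ admits a pivotal structure. \qed
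\end{cor}

\section{Spin categories}\label{sec:spin}

\subsection{Stacking}\label{stacking}

A {\em spin category} is a modular category $\B$ with an invertible object $f$, the {\em fermion}, such that $f\ot f\simeq\one$, $d(f)=1$ and $\theta_f=-1$. By \eqref{trace}, $c_{f,f}=-1$. A simple object $X$ is {\em even} if $b(f,X)=1$ and {\em odd} if $b(f,X)=-1$. Reverses and conjugates of spin categories are spin categories.

We write $\B_1\approx\B_2$ if there is a braided equivalence which matches the fermions. {\em It is not required to preserve the twists.}

Let $\B_1,\dots,\B_n$ be spin categories. In $\B_1\bt\dots\bt\B_n$, the products of an even number of the fermions form a group $K$ of order $2^{n-1}$. They span a Tannakian subcategory. Their direct sum is therefore a connected \'etale (commutative and separable) algebra, uniquely up to isomorphism. The {\em stacking}
$$\B_1\star\dots\star\B_n$$
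is the category of local modules over this algebra. It is a spin category, whose fermion is the common image of the fermions of the factors. We use the following standard properties of local modules, see \cite{ko}, \cite[\S\,4]{ffrs} and \cite[\S\,3]{dmno}.

\begin{itemize}
\item[(S1)] The underlying braided category depends only on the braidings and the fermions, so $\star$ respects $\approx$. It commutes with reversal and with conjugation. It is commutative, and it is associative because local modules can be formed in stages.
\item[(S2)] $\FPdim(\B_1\star\dots\star\B_n)=4^{1-n}\prod_i\FPdim(\B_i)$.
\item[(S3)] The simple objects come from the $K$-orbits of tuples $(X_1,\dots,X_n)$ of simple objects of equal parity. The free module $[X_1,\dots,X_n]$ has the same parity, dimension $\prod_i d(X_i)$ and twist $\prod_i\theta_{X_i}$. It is simple if the stabiliser of the tuple is trivial.

If the stabiliser has order two, the free module is a sum of two non-isomorphic simple objects $[X_1,\dots,X_n]_\pm$, each with half its dimension and half its Frobenius--Perron dimension. A character of $K$ which is non-trivial on the stabiliser is an automorphism of the algebra. It induces a braided autoequivalence which exchanges these two objects and fixes all free modules.
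\end{itemize}
Larger stabilisers will not occur.

\subsection{Three examples}

For the rest of this section and the next, put
$$\zeta=e^{2\pi i/32}\ ,\qquad a=\zeta^2+\zeta^{-2}=2\cos(\pi/8)\ ,$$
and fix an automorphism $\tau$ of $\CC$ with $\tau(\zeta)=\zeta^3$. Since $\sqrt2=\zeta^4+\zeta^{-4}$, we have
\begin{equation}\label{numbers}
a^2=2+\sqrt2\ ,\qquad \tau(\sqrt2)=-\sqrt2\ ,\qquad a\,\tau(a)=\sqrt2\ .
\end{equation}

The Temperley--Lieb category $TL(\alpha)$ is the linear monoidal category freely generated by a self-dual object, with duality morphisms $\iota:\one\to X\ot X$ and $\pi:X\ot X\to\one$ such that $\pi\iota=-\alpha^2-\alpha^{-2}$. Its braiding is given by $c_{X,X}=\alpha+\alpha^{-1}\iota\pi$.

Let $\M$ be the quotient of the additive and idempotent completion of $TL(\zeta)$ by the tensor ideal generated by the Jones--Wenzl projector on seven strands. This ideal is the ideal of negligible morphisms \cite{gw}, and $\M$ is the modular category $su(2)_6$. We give it the spherical structure with positive dimensions. Its simple objects $X_n$, abbreviated to $n$ in tuples, have $\theta_{X_n}=\zeta^{n(n+2)}$:
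$$
\begin{array}{c|ccccccc}
n&0&1&2&3&4&5&6\\ \hline
d&1&a&1+\sqrt2&\sqrt2\,a&1+\sqrt2&a&1\\
\theta&1&\zeta^3&i&\zeta^{15}&-i&\zeta^3&-1
\end{array}
$$
The fermion is $X_6$. We have $X_6\ot X_n\simeq X_{6-n}$, and the parity of $X_n$ is that of $n$. The same construction applied to $TL(\zeta^{-1})$ gives $\M^\rev$.

Let $\I$ be the Ising category $so(7)_1$. Its simple objects are $\one$, the fermion $f$, and an odd object $\sigma\simeq f\ot\sigma$ with
$$d(\sigma)=\sqrt2\ ,\qquad\theta_\sigma=e^{2\pi i\cdot 7/16}=\zeta^{14}\ .$$

Let $\cS$ be the pointed modular category of the quadratic form $q(k)=\zeta^{4k^2}$ on $\ZZ/4$, with all dimensions equal to $1$. Its fermion is $k=2$. The objects $k=1,3$ are odd and have twist $\zeta^4$.

\subsection{Two equivalences}

\begin{lem}\label{su26}
$\M^\rev\approx\M\star\I$.
\end{lem}
\begin{proof}
By (S3), all simple objects of $\M\star\I$ have positive dimension, so $d=\FPdim$. The even simple objects are $\one$, the fermion, and two objects of dimension $1+\sqrt2$. The odd ones are $[1,\sigma]$ and $[3,\sigma]_\pm$. Put $Y=[3,\sigma]_+$. Then $d(Y)=a$ and $\theta_Y=\zeta^{15+14}=\zeta^{-3}$.

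We first show that $Y$ is self-dual. The object $Y\ot Y$ is even and has dimension $2+\sqrt2$. Hence $Y\ot Y\simeq u\oplus Z$, with $u$ invertible and $Z$ simple of dimension $1+\sqrt2$. Let $\lambda$ and $\mu$ be the eigenvalues of $c_{Y,Y}$ on $u$ and $Z$. By \eqref{bal} and \eqref{trace},
\begin{equation}\label{eigen}
\lambda^2\theta_Y^2=\theta_u\ ,\qquad \mu^2\theta_Y^2=\theta_Z\ ,\qquad \lambda+(1+\sqrt2)\mu=a\,\theta_Y\ .
\end{equation}
In particular $|\lambda|=|\mu|=1$. Taking absolute values in the last equation gives $\lambda/\mu+\mu/\lambda=-\sqrt2$. So $\lambda/\mu=-\zeta^{-4e}$ with $e=\pm1$, and
$$\lambda/\mu+1+\sqrt2=1+\zeta^{4e}=a\,\zeta^{2e}\ .$$
Now \eqref{eigen} yields $\mu=\zeta^{-3-2e}$, $\lambda=-\zeta^{-3-6e}$ and $\theta_u=\zeta^{-12(1+e)}$. Since $\theta_u=\pm1$, we must have $e=-1$. Thus $\theta_u=1$, so $u=\one$, and $\mu=\zeta^{-1}$.

Choose duality morphisms $\iota:\one\to Y\ot Y$ and $\pi:Y\ot Y\to\one$. The scalar $\delta=\pi\iota$ satisfies $\delta^2=|Y|^2=a^2$. We can write $c_{Y,Y}=\mu+\nu\,\iota\pi$ for some $\nu$. Naturality of the braiding and the zig-zag identities give
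\begin{align*}
\id\ot\pi&=(\pi\ot\id)(\id\ot c_{Y,Y})(c_{Y,Y}\ot\id)\\
&=(\mu^2+\mu\nu\delta+\nu^2)\,(\pi\ot\id)+\mu\nu\,(\id\ot\pi)\ .
\end{align*}
The morphisms $\pi\ot\id$ and $\id\ot\pi$ are linearly independent: compose them with $\iota\ot\id$ and $\id\ot\iota$, and use $\delta^2\neq1$. Hence $\nu=\mu^{-1}$ and $\delta=-\mu^2-\mu^{-2}$. We obtain a braided monoidal functor $TL(\zeta^{-1})\to\M\star\I$ which sends the generator to $Y$.

Let $Y_n$, $n\le7$, be the image of the Jones--Wenzl projector on $n$ strands. The recursion $Y_n\ot Y\simeq Y_{n-1}\oplus Y_{n+1}$ gives $d(Y_n)=\sin((n+1)\pi/8)/\sin(\pi/8)$. So $d(Y_7)=0$, and therefore $Y_7=0$. Our functor thus descends to a braided tensor functor $\M^\rev\to\M\star\I$.

A braided tensor functor from a non-degenerate braided fusion category to a braided fusion category is fully faithful \cite[Cor.\,3.26]{dmno}. By (S2), the source and target have the same Frobenius--Perron dimension, so the functor is an equivalence. It matches the fermions, since these are the only non-trivial invertible objects.
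\end{proof}

The next equivalence does not preserve dimensions. It is the origin of the counterexample.

\begin{lem}\label{sign}
$\I\star\I^\tau\star\cS^\rev\approx\cS$.
\end{lem}
\begin{proof}
The even simple objects of the left-hand side are $\one$ and the fermion. The odd tuples $(\sigma,\sigma,1)$ and $(\sigma,\sigma,3)$ form one orbit, with stabiliser of order two. They give two simple objects of Frobenius--Perron dimension $1$. So the category is pointed, with four simple objects. For an odd simple object $v$, we get from (S3) and \eqref{numbers}
$$d(v)=\tfrac12\cdot\sqrt2\cdot(-\sqrt2)=-1\ ,\qquad\theta_v=\zeta^{14}\,\zeta^{42}\,\zeta^{-4}=-\zeta^4\ .$$
By \eqref{trace}, the quadratic form has the value $q(v)=c_{v,v}=\theta_v/d(v)=\zeta^4$. Then $q(v\ot v)=q(v)^4=-1$, so $v\ot v$ is the fermion and $v$ has order four. The quadratic form is therefore that of $\cS$, and it determines the braided category \cite{js}.
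\end{proof}

\section{The counterexample}\label{sec:main}

\subsection{A mirror symmetric category with imaginary Gauss sums}

Define
$$\N=\M\star\M^\tau\star\cS\ .$$
The non-trivial elements of $K$ send a tuple $(m,n,k)$ to $(6-m,6-n,k)$, $(6-m,n,k+2)$ and $(m,6-n,k+2)$. The $32$ even tuples form eight free orbits. The $18$ odd tuples form four free orbits and the orbit $\{(3,3,1),(3,3,3)\}$. So $\N$ has rank $14$. From (S3) and \eqref{numbers} we find:
$$
\begin{array}{c|c|c|c|c}
\text{parity}&\text{object}&\FPdim&d&\theta\\ \hline
\text{even}&[0,0,0]&1&1&1\\
&[2,0,0]&1+\sqrt2&1+\sqrt2&i\\
&[0,2,0]&1+\sqrt2&1-\sqrt2&-i\\
&[2,2,0]&3+2\sqrt2&-1&1\\ \hline
\text{odd}&[1,1,1],\ [1,1,3]&2+\sqrt2&\sqrt2&-1\\
&[3,3,1]_+,\ [3,3,1]_-&2+\sqrt2&-\sqrt2&1\\
&[3,1,1]&2+2\sqrt2&2&e^{-\pi i/4}\\
&[1,3,1]&2+2\sqrt2&-2&e^{-3\pi i/4}
\end{array}
$$
The remaining four simple objects are $f\ot X$ for the even objects $X$ in the table. They have the same dimensions as $X$ and the opposite twist. In particular $\dim\N=32$ and $\FPdim\N=96+64\sqrt2$.

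\begin{prop}\label{mirror}
(i) The braided category $\N$ has exactly two twists. Their Gauss sums are $-4\sqrt2\,i$ and $4\sqrt2\,i$.

\smallskip\noindent
(ii) There is a braided equivalence $T:\N^\rev\to\N$.

\smallskip\noindent
(iii) Every such $T$ satisfies $d(TX)=d(X)$ for even $X$ and $d(TX)=-d(X)$ for odd $X$.

\smallskip\noindent
(iv) One can choose $T$ such that $T^2X\simeq X$ for all simple $X$.
\end{prop}
\begin{proof}
(i) The table shows that $\Inv(\N)=\{\one,f\}$. By Lemma \ref{twists}, the twists are $\theta$ and $\theta^f$, and their Gauss sums are opposite. The contributions of the even objects cancel in pairs. Hence
$$p(\N,\theta)=-4+4+4\big(e^{-\pi i/4}+e^{-3\pi i/4}\big)=-4\sqrt2\,i\ .$$

(ii) Using (S1), Lemma \ref{su26}, its conjugate under $\tau$, and Lemma \ref{sign}, we get
\begin{align*}
\N^\rev&\approx(\M\star\I)\star(\M^\tau\star\I^\tau)\star\cS^\rev\\
&\approx\M\star\M^\tau\star(\I\star\I^\tau\star\cS^\rev)\ \approx\ \N\ .
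\end{align*}

(iii) The equivalence $T$ carries the twist $\theta^{-1}$ of $\N^\rev$ to a twist on $\N$ with Gauss sum $\overline{p(\N,\theta)}=4\sqrt2\,i$. This must be $\theta^f$, whose dimension function is $b(f,X)d(X)$. Thus $b(f,TX)\,d(TX)=d(X)$. Since $Tf\simeq f$, the functor $T$ preserves parity, and the claim follows.

(iv) Each of the four pairs $\{X,f\ot X\}$ of even simple objects is determined by its dimension. By (iii), $T$ preserves each of these pairs and exchanges $[3,1,1]$ with $[1,3,1]$. So $T^2$ fixes these ten objects.

Moreover, $T$ exchanges the pairs $\{[1,1,1],[1,1,3]\}$ and $\{[3,3,1]_\pm\}$. On these four objects it is therefore an involution or a $4$-cycle. In the second case, compose $T$ with the braided autoequivalence from (S3), which exchanges $[3,3,1]_\pm$ and fixes all other simple objects.
\end{proof}

\begin{remark}\label{crossed}
Part (iii) already contradicts the conjecture. View $T$ as a tensor autoequivalence of $\N$. Its isomorphism class has finite order $n$ \cite[Thm.\,4.15]{eno2}. The obstruction to a corresponding action of $\ZZ/n$ lies in $H^3(\ZZ/n,\ZZ/2)$, and it vanishes after inflation to $\ZZ/2n$.

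The crossed product $\N\rtimes\ZZ/2n$ is a fusion category containing an invertible object $t$ with $t\ot X\ot t^{-1}\simeq TX$ for $X\in\N$. A pivotal structure on it would restrict to one on $\N$ for which $X$ and $TX$ have equal dimensions. But for both pivotal structures on $\N$, these dimensions are non-zero and opposite when $X$ is odd and simple.
\end{remark}

\subsection{The extension}

We now pass to a smaller extension, for which we can control the whole Morita class.

\begin{thm}\label{main}
There is a faithfully $\ZZ/2$-graded fusion category $\C$ with trivial component $\N$ and the following properties.

\smallskip\noindent
(i) Every twist on $\Z(\C)$ has Gauss sum $-64$.

\smallskip\noindent
(ii) Neither $\C$ nor any fusion category Morita equivalent to it admits a pivotal structure.

\smallskip\noindent
(iii) The category $\C$ has rank $28$, $\dim\C=64$ and $\FPdim\C=192+128\sqrt2$.
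\end{thm}

The construction uses the following part of extension theory \cite[Thms.\,1.1, 1.3]{eno2}. Let $\A_0$ be a fusion category, and let $\rho$ be a homomorphism from a finite group $G$ to the group of isomorphism classes of braided autoequivalences of $\Z(\A_0)$. Suppose that
$$H^3\big(G,\Inv\Z(\A_0)\big)=0\ ,\qquad H^4(G,\CC^\times)=0\ .$$
Then there is a faithfully $G$-graded fusion category with trivial component $\A_0$ for which $G$ acts on $\Z(\A_0)$ by $\rho$.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $T$ as in Proposition \ref{mirror}\,(iv). As $\N$ is non-degenerate, we have braided equivalences
\begin{equation}\label{centre}
\Z(\N)\ \simeq\ \N\bt\N^\rev\ \xrightarrow{\ \id\bt T\ }\ \N\bt\N\ .
\end{equation}
Let the generator $g$ of $\ZZ/2$ act on $\N\bt\N$ by exchanging the factors. The group $\Inv(\N\bt\N)=\ZZ/2\times\ZZ/2$ is then an induced module, so its third cohomology vanishes. Also $H^4(\ZZ/2,\CC^\times)=0$. Let $\C$ be an extension of $\N$ which realises this action. We use the notation of Section \ref{graded}, and we write $\varepsilon$ for the non-trivial simple object of $\E$.

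(i) Let $\vartheta$ be a twist on $\Z(\C)$. The objects $f\bt\one$ and $g(f\bt\one)=\one\bt f$ are not isomorphic. Hence $W=\Ind(f\bt\one)$ is a simple object of $\E'$, and $\varepsilon\ot W\simeq W$. Equation \eqref{bal} gives $\vartheta_W=\vartheta_\varepsilon\vartheta_W$, so $\vartheta_\varepsilon=1$.

By Lemma \ref{descent}, $\vartheta$ descends to a twist on $\N\bt\N$ which is invariant under the exchange. Such a twist has the form $\theta'\bt\theta'$ for a twist $\theta'$ on $\N$. By Proposition \ref{mirror}\,(i),
$$p(\Z(\C),\vartheta)=2\,p(\N,\theta')^2=2\,(\pm4\sqrt2\,i)^2=-64\ .$$

(ii) This follows from (i) and Corollary \ref{criterion}.

(iii) Both dimensions of $\C$ are twice those of $\N$. For a fusion category $\A$, let $L_\A$ be the image of $\one$ under the adjoint of the forgetful functor $\Z(\A)\to\A$. Its underlying object is $\bigoplus_X X\ot X^*$, so $\dim\End(L_\A)$ is the rank of $\A$.

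The object $L_\C$ lies in $\E'$, and composing adjoints gives $L_\C\simeq\Ind(L_\N)$. Under \eqref{centre} we have $L_\N\simeq\bigoplus_X X\bt T(X^*)$. So the rank of $\C$ is
$$\dim\Hom\big(L_\N,\,L_\N\oplus g(L_\N)\big)=14+\#\{X: T^2X\simeq X\}=28\ .\qedhere$$
\end{proof}

\begin{cor}
A fusion category Morita equivalent to a spherical fusion category need not admit a pivotal structure.
\end{cor}
\begin{proof}
The double dual functor defines an action of $\ZZ/2$ on $\C$, and the equivariantisation $\C^{\ZZ/2}$ is spherical \cite[\S\,7.21]{egno}. It is Morita equivalent to the crossed product $\C\rtimes\ZZ/2$, which contains $\C$ as a fusion subcategory.
\end{proof}

\section{Examples from conformal embeddings}\label{sec:family}

\subsection{An infinite family}

For odd $n$, let $\I_n=so(n)_1$ be the Ising modular category with $d(\sigma)=\sqrt2$ and $\theta_\sigma=t_n$, where $t_n=e^{2\pi in/16}$. Its Gauss sum is $2t_n$.

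We need two facts from \cite[App.\,B]{dgno}. First, a braided Ising category is determined up to equivalence by the eigenvalue $\lambda$ of $c_{\sigma,\sigma}$ on $\one\subset\sigma\ot\sigma$, and $\lambda$ is a primitive $16$th root of unity. Second, $\theta_\sigma\,d(\sigma)=\lambda^{-1}(\lambda^2+\lambda^{-2})$. Applied to $\I_n$, this gives
\begin{equation}\label{ising}
\lambda_n=t_n^{-1}\quad\text{for }n\equiv\pm1\ (\mathrm{mod}\ 8)\ ,\qquad
\lambda_n=-t_n^{-1}\quad\text{for }n\equiv\pm3\ (\mathrm{mod}\ 8)\ .
\end{equation}

Let $\B_r$ be the modular category of the affine Lie algebra of type $C_r$ at level $r+1$, with positive dimensions and twist $\theta$. Its only non-trivial invertible object $J$ has conformal weight $r(r+1)/4$ \cite{fu}. In particular,
\begin{equation}\label{boson}
\theta_J=1\qquad\text{if }r\equiv3\ (\mathrm{mod}\ 4)\ .
\end{equation}

Since $r+1$ is the dual Coxeter number, the adjoint representation gives a conformal embedding into $so(n_r)_1$, where $n_r=r(2r+1)$. For odd $r$ we thus have a connected \'etale algebra $A_r\in\B_r$ with trivial twist, whose local modules form the modular category $\I_{n_r}$; see \cite{hkl} and \cite[\S\,6]{dmno}. By \cite[Thm.\,4.5]{ko},
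\begin{equation}\label{gaussB}
p(\B_r,\theta)=2\,t_{n_r}\,d(A_r)\ .
\end{equation}
The fusion category of all $A_r$-modules has global dimension $\dim(\B_r)/d(A_r)$. So $d(A_r)$ is a ratio of two global dimensions, and all its Galois conjugates are positive.

\begin{thm}\label{family}
Let $r\equiv3$ and $s\equiv7\pmod 8$. Choose an automorphism $\tau$ of $\CC$ with $\tau(\lambda_{n_s})=\lambda_{n_r}^{-1}$. Then the modular category
$$\Z_{r,s}=\B_r\bt\B_s^\tau$$
is braided equivalent to the centre of a fusion category. No fusion category with this centre admits a pivotal structure.
\end{thm}
\begin{proof}
The automorphism exists because all primitive $16$th roots of unity are conjugate. By its choice, $\I_{n_s}^\tau$ is braided equivalent to $\I_{n_r}^\rev$. So the local modules over $A_r\bt A_s^\tau$ form the braided category $\I_{n_r}\bt\I_{n_r}^\rev\simeq\Z(\I_{n_r})$. This category contains a Lagrangian algebra, that is, a connected \'etale algebra with a single simple local module. Forming local modules in stages, we obtain a Lagrangian algebra $L\in\Z_{r,s}$. Therefore $\Z_{r,s}$ is the centre of the fusion category of $L$-modules \cite[\S\,4]{dmno}.

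We have $n_r\equiv5$ and $n_s\equiv1\pmod 8$. By \eqref{ising},
$$t_{n_r}\,\tau(t_{n_s})=-\lambda_{n_r}^{-1}\,\tau(\lambda_{n_s})^{-1}=-1\ .$$
Hence, by \eqref{gaussB}, the product twist on $\Z_{r,s}$ has the Gauss sum
$$-4\,d(A_r)\,\tau\big(d(A_s)\big)<0\ .$$
By \eqref{boson}, all four invertible objects of $\Z_{r,s}$ have twist $1$. By Lemma \ref{twists}, every twist has this same Gauss sum. Now apply Proposition \ref{positive}.
\end{proof}

The ranks of the $\Z_{r,s}$ are unbounded, so the theorem gives infinitely many Morita classes. The first one comes from the conformal embeddings $sp(6)_4\subset so(21)_1$ and $sp(14)_8\subset so(105)_1$.

\subsection{b-algebras with half-integer spin}

The b-algebra axiom $x(yz)=y(xz)$ of \cite{dr} makes sense for an object $L$ with multiplication $m$ in a braided monoidal category. Suppressing associators, it reads
$$m\,(\id\ot m)\,(c_{L,L}\ot\id)=m\,(\id\ot m)\ .$$
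It expresses that $L$ has trivial monodromy with itself. Every commutative associative algebra satisfies it, and in particular every Lagrangian algebra does. An extension of a vertex operator algebra must in addition have integer spin, which means $\theta_L=\id$ \cite{hkl}. The next statement shows that one cannot always arrange this by choosing a suitable twist.

\begin{cor}\label{spin}
The category $\Z_{r,s}$ contains Lagrangian algebras. For every Lagrangian algebra $L$ and every twist $\theta$ on $\Z_{r,s}$, some simple summand $X$ of $L$ has $\theta_X=-1$.
\end{cor}
\begin{proof}
Existence was shown in the proof of Theorem \ref{family}. By Lemma \ref{twists}, any twist differs from the product twist by signs, so it is ribbon. The pairing $L\ot L\to L\to\one$ is non-degenerate and invariant under the braiding. By \eqref{bal}, this gives $\theta_X^2=\theta_X\theta_{X^*}=1$ for each simple summand $X$ of $L$.

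If $\theta_L=\id$, the pivotal structure of $\Z_{r,s}$ descends to the fusion category of $L$-modules \cite[\S\,1]{ko}. The centre of that category is $\Z_{r,s}$, so this contradicts Theorem \ref{family}.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

The examples leave several versions of the conjecture undecided.
\begin{itemize}
\item
Does every braided fusion category admit a twist? The centres in Theorem \ref{family} do. By \cite{sh}, the question is whether the double dual functor of every fusion category is monoidally isomorphic to conjugation by an invertible object. This is the form of the conjecture which appears in \cite{lr}.
\item
Does every pivotal fusion category admit a spherical structure? By Proposition \ref{positive}, the Gauss sum cannot detect a counterexample to this.
\item
What is the smallest rank of a fusion category with no pivotal structure? We make no claim that $28$ is optimal.
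\end{itemize}

\end{document}
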